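\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\HH{\mathbb{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cV{\mathcal{V}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fZ{\mathfrak{Z}}
\newcommand\MW{M^{\mathcal{W}}}
\newcommand\nab{\overline{\nabla}}
\newcommand\St{\mathsf{St}}
\newcommand\Osc{\mathsf{Osc}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\RHom{\mathbf{R}\!\operatorname{Hom}}
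\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Stab{\operatorname{Stab}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\ch{\operatorname{ch}}
\newcommand\td{\operatorname{td}}
\newcommand\rk{\operatorname{rk}}
\newcommand\shc{\operatorname{shc}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Stability conditions over the stringy K\"ahler moduli space\\ of a GIT quotient via quantisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stringy K\"ahler moduli space (SKMS) has one description through Bridgeland stability conditions and another, due to Halpern-Leistner--Sam, through windows in GIT.
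We prove that they agree, in every dimension and Picard rank, for generic GIT quotients of the sum of a symplectic and an adjoint representation.
This includes framed symmetric quivers, Lawrence toric stacks and the universal flop of length $2$.
We construct a holomorphic family of stability conditions with central charge $\int e^{-t}\ch\sqrt{\td}$ over the entire universal cover of the SKMS.
It joins the large volume limits of all the GIT chambers, and its monodromy is given by window shifts.
The proof identifies windows with the Steinberg block of a quantisation in characteristic $p$, and uses this to rescale stability conditions from large volume to arbitrary volume.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Two descriptions of the SKMS}

Mirror symmetry attaches to a Calabi--Yau variety $X$ a stringy K\"ahler moduli space (SKMS), whose fundamental group should act on $D^b(X)$.
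Following Douglas, Bridgeland proposed that it should be a submanifold of the space of stability conditions, taken modulo autoequivalences \cite{Br09}.
For threefold flops this was made precise by Toda \cite{Toda} and Hirano--Wemyss \cite{HW}.

When $X$ is a GIT quotient of a quasi-symmetric representation, Halpern-Leistner--Sam gave a combinatorial definition \cite{HLS}, building on \cite{SVdB}.
Their SKMS is the complement of a complexified periodic hyperplane arrangement, divided by the character lattice.
Its fundamental group acts by window shifts and line bundle twists.
No stability conditions appear in this construction.

Varshney showed that the two definitions give the same space and the same monodromy for flops of length $2$ \cite{Var}.
The method was to present the universal flop as a GIT quotient, compute its SKMS, and compare the answer with \cite{HW}.
Our aim is to prove a general comparison, by constructing the stability conditions from the GIT problem.

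\subsection{Stability conditions in higher dimensions}

For a threefold flop the exceptional fibre is a curve.
The central charge is then linear in the K\"ahler parameter, so one heart of finite length serves on an entire vertical strip of the SKMS.
When the fibre has higher dimension, the central charge is a polynomial of higher degree, and such a heart only describes a neighbourhood of the real locus.

There are general results at both ends of the SKMS.
At large volume, Li constructed stability conditions on all smooth projective varieties \cite{Li}.
This was extended to projective schemes and to certain total spaces of vector bundles in \cite{LLL}, and the support property was strengthened in \cite{Ch,GRRZ}.
In general these constructions require the volume to exceed a threshold depending on the equations of the variety.
Near the real locus, Anno--Bezrukavnikov--Mirkovi\'c constructed stability conditions on resolved Slodowy slices from dimension polynomials of modular representations \cite{ABM}.
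They raise the question of extending such real families over the whole complexified complement of the arrangement, and point out the difficulties.
The two ends have been joined in individual cases, such as local $\PP^2$ \cite{BM}.

\subsection{Quantisable representations}\label{sec:setup}

Let $G$ be a connected reductive group with maximal torus $T$, character lattice $M$ of $T$, and Weyl group $\mathcal W$.
We call a representation $V$ \textit{quantisable} if
\[
V\cong U\oplus\fh,
\]
where $U$ is a symplectic representation, and $\fh$ is the Lie algebra of a connected reductive group $H$, on which $G$ acts through a homomorphism $G\to H$.
Either summand may be zero.
A point of $\MW_\RR$ is \textit{generic} if it lies in no proper subspace of $M_\RR$ spanned by weights of $V$.
Throughout, we assume the following.
\begin{quote}
$(*)$\quad $V$ is quantisable, generic points exist, and for generic $\ell$ the semistable locus $V^{ss}(\ell)$ contains a point with trivial stabiliser.
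\end{quote}
The existence of generic points is the hypothesis of \cite{HLS}.
It makes the quotients $[V^{ss}(\ell)/G]$ smooth Deligne--Mumford stacks, and we allow them to have orbifold points.

\begin{example}
The assumption holds for $W\oplus W^*$ with $W$ a faithful representation of a torus.
It holds for the representation space of a symmetric quiver with symmetric framing, whenever the generic semistable locus is non-empty: opposite arrows and pairs of loops contribute to $U$, and any remaining loops to $\fh$.
In particular it holds for all standard and Grassmannian flops.
It also holds for the GIT problem of \cite{Var}, which is the cotangent space of $\CC^2\oplus\mathfrak{sl}_2$ with $G=GL_2$.
\end{example}

Let $\mathcal H\subset\MW_\RR$ be the arrangement of \cite{HLS}, recalled in \S\ref{sec:windows}.
The components of its complement are the \textit{alcoves}.
Put $\Omega=\MW_\CC\setminus\mathcal H_\CC$, so that the SKMS is $\Omega/\MW$.
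A \textit{chamber} is a component of what remains of $\MW_\RR$ after removing the non-generic points and the linear hyperplanes parallel to those of $\mathcal H$.
A chamber $\fc$ determines a quotient $X_\fc=[V^{ss}/G]$ and a contractible set
\[
\Omega_\fc=\{t\in\Omega\mid \Im t\in\overline\fc\},
\]
which contains every alcove.
For $X=X_\fc$, let $\cD(X)\subset D^b(X)$ be the subcategory of objects supported over the origin of $V/\!/G$.
Each alcove $C$ gives a window, and hence a heart $\cA_C\subset\cD(X)$ of finite length.
The central charge we use is
\[
Z_t(E)=\int_X e^{-t}\ch(E)\sqrt{\td X},\qquad t\in\MW_\CC.
\]
Its definition for orbifolds is given in \S\ref{sec:charge}.

\subsection{Results and structure}

Fix a chamber $\fc$ and write $X=X_\fc$.
Let $\widetilde\Omega\to\Omega$ be the universal cover, and fix a lift $\Omega_\fc\subset\widetilde\Omega$.
We write $\Stab\cD(X)$ for the space of stability conditions satisfying the support property on the whole Grothendieck group.

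\begin{thm}[\S\ref{sec:gluing}]\label{thm:main}
Assume $(*)$. There is a unique holomorphic map
\[
\sigma:\widetilde\Omega\to\Stab\cD(X)
\]
such that:
\begin{enumerate}[(1)]
\item at a point lying over $t\in\Omega$, the central charge is $Z_t$;
\item at a point of an alcove $C\subset\Omega_\fc$, the category of semistable objects of phase $0$ is $\cA_C$.
\end{enumerate}
Moreover:
\begin{enumerate}[(1),start=3]
\item $\sigma$ is equivariant for $\pi_1(\Omega/\MW)$, acting on the source by deck transformations and on the target by the autoequivalences of Halpern-Leistner--Sam;
\item at a point over $t$ with $\Im t$ in a chamber $\fc'$, after parallel transport to $\cD(X_{\fc'})$, every simple sheaf is stable of phase $0$. In particular this applies to the skyscraper sheaves of the central fibre.
\end{enumerate}
\end{thm}

This gives the comparison between the two descriptions of the SKMS.

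\begin{cor}[\S\ref{sec:gluing}]\label{cor:main}
Suppose also that the unstable locus has codimension at least $2$.
Then $t\mapsto Z_t$ embeds $\Omega$ in the space of central charges.
Let $\Stab_\Omega\subset\Stab\cD(X)$ be the connected component of the preimage of $\Omega$ which contains the image of $\sigma$.
Then $\Stab_\Omega\to\Omega$ is a regular covering, and the quotient of $\Stab_\Omega$ by the group generated by window shifts and line bundle twists is the SKMS of Halpern-Leistner--Sam.
\end{cor}

The proof goes through characteristic $p$.
There $V$ has a quantisation $A$, the tensor product of a Weyl algebra and an enveloping algebra.
Equivariant $A$-modules deform sheaves on $X$.
We show that one block of the deformed category, the Steinberg block, is again the category of sheaves on $X$ near the central fibre.
The line bundle of a character $\lambda$ deforms, and its component in this block is a vector bundle $\Theta(\lambda)$.
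These bundles recover the windows.

\begin{prop}[=\ref{lem:weights}, \ref{prop:asymp}, \ref{lem:positive}]
There is an integer $d$ with the following property.
Let $\lambda/p$ range over a compact subset of an alcove $C$.
For $p\gg0$, the irreducible summands of $\Theta(\lambda)$ are exactly the generators of the window of $C$.
The generator dual to a simple object $S\in\cA_C$ has multiplicity $p^d\bigl(Z_{\lambda/p}(S)+O(1/p)\bigr)$.
\end{prop}

It follows that deforming a stability condition along the quantisation divides its K\"ahler parameter by $p$.
The threshold in Li's construction is independent of $p$, so it disappears as $p\to\infty$.

Quantisation in characteristic $p$ was introduced as a source of tilting bundles in \cite{BK,BMR,Ka}, and its dimension polynomials were used as central charges in \cite{ABM}.
Our rescaling is modelled on the use of the Higgs--de Rham flow \cite{LSZ} in Langer's proof of Bogomolov's inequality \cite{Langer}, and on the use of isogenies in \cite{BMS,Li}.

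Section \ref{sec:large} gives the version of Li's construction that we need.
Section \ref{sec:steinberg} studies the Steinberg block, and Section \ref{sec:skms} proves the main results.
Appendix \ref{app} shows that stability conditions pass from the special fibre of a deformation to its generic fibre.

We do not treat quasi-symmetric representations which are not quantisable.
For these the central charge is not expected to be polynomial in general, as the case of local $\PP^2$ indicates.
We also do not claim that $\sigma$ is injective.

\subsection*{Conventions}
The results are over $\CC$.
We write $\Phi^+$ for the positive roots, $\rho$ for their half sum, and $L(\mu)$ for the irreducible representation of highest weight $\mu$.
A representation and the associated bundle on a quotient stack have the same name.
Characters of $G$ are identified with $\MW$ and written additively.
The open upper half-plane is $\HH$, and $\arg$ takes values in $(-\pi,\pi]$.
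An expression such as $\chi(\cO(s),E)$ with $s$ complex means the value of the Hilbert polynomial.

\section{Preliminaries}

\subsection{Windows}\label{sec:windows}

Let $\Psi^+$ be the multiset consisting of the weights of a $T$-stable Lagrangian in $U$ and the restrictions to $T$ of the positive roots of $H$.
The weights of $V$ are then $\pm\Psi^+$, together with $\rk H$ zeros.
For a cocharacter $\nu$ of $T$ put
\[
\eta_\nu=\sum_{\beta\in\Psi^+}|\langle\nu,\beta\rangle|-\sum_{\alpha\in\Phi^+}|\langle\nu,\alpha\rangle|,
\qquad
\nab=\{\mu\in M_\RR\mid\langle\nu,\mu\rangle\le\eta_\nu/2\text{ for all }\nu\}.
\]
The arrangement $\mathcal H$ consists of the $\theta\in\MW_\RR$ for which the boundary of $\theta+\nab$ meets $M$.
It is locally finite and $\MW$-periodic.
For an alcove $C$, let $W_C$ be the set of dominant weights in $\theta+\nab$, for any $\theta\in C$.

\begin{thm}[{\cite[Theorem 3.2, \S4, \S6]{HLS}}]\label{thm:HLS}
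For each alcove $C$ and chamber $\fc$, the representation $L_C=\bigoplus_{\mu\in W_C}L(\mu)$ gives a tilting bundle on $X_\fc$.
Its summands form a basis of $K_0(X_\fc)$, and its endomorphism algebra is $(\End L_C\otimes\CC[V])^G$, which is independent of $\fc$.

There is a local system of triangulated categories on $\Omega$ which is constant with value $D^b(X_\fc)$ on $\Omega_\fc$, these trivialisations being identified over $C$ by the tilting equivalences.
It is equivariant for $\MW$, which acts by tensor product.
\end{thm}

Here local systems are taken up to isomorphism of functors.
The equivalences preserve the subcategories $\cD(X_\fc)$.
The heart $\cA_C\subset\cD(X)$ consists of the $E$ with $\RHom(L_C,E)$ concentrated in degree zero.
The endomorphism algebra is non-negatively graded, and is a product of copies of $\CC$ in degree zero.
Hence $\cA_C$ has finite length, and its simple objects $S_\mu$, for $\mu\in W_C$, satisfy $\chi(L(\mu),S_{\mu'})=\delta_{\mu\mu'}$.

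Until \S\ref{sec:gluing} we fix the chamber $\fc$.
Let $Y$ be the coarse space of $X=X_\fc$. It is projective over $Y_0=V/\!/G$.

\subsection{The central charge}\label{sec:charge}

Let $R(G)_\CC=\CC[T]^{\mathcal W}$ be the representation ring, and let $I$ be the ideal of those $L$ with $\chi(L,E)=0$ for all $E\in\cD(X)$.
Then
\[
\cK:=R(G)_\CC/I=\Hom(K_0\cD(X),\CC)
\]
is a finite dimensional algebra, and each window gives a basis of it.

Let $\Sigma\subset T$ be the set of elements with a fixed point in $V^{ss}$.
It is finite and closed under taking powers.
By the localisation theorem \cite{Tho}, $\cK$ is supported on $\Sigma/\mathcal W$.
An element of $\cK$ is therefore specified by a $\mathcal W$-invariant collection of germs of functions at the points of $\Sigma$, and depends only on their jets of some fixed order.
Put $\shc(z)=\sinh(z/2)/(z/2)$.
Let $\gamma_t\in\cK$ be zero near $\Sigma\setminus\{1\}$, and near $1$ let it be
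\[
\gamma_t(e^x)=e^{t(x)}\,\frac{\prod_{\beta\in\Psi^+}\shc\beta(x)}{\prod_{\alpha\in\Phi^+}\shc\alpha(x)}.
\]
We define
\[
Z_t(E):=\chi(\gamma_t,E),
\]
which is a polynomial in $t$.
The fraction above is $(\td X)^{-1/2}$, so when $X$ is a variety Riemann--Roch gives the formula of the introduction.
For every alcove $C$ we have
\begin{equation}\label{eq:expand}
\gamma_t=\sum_{\mu\in W_C}Z_t(S_\mu)\,[L(\mu)].
\end{equation}

A simple sheaf in $\cD(X)$ has the form $\cO_x\otimes\varrho$, with $\varrho$ an irreducible representation of the stabiliser $\Gamma_x$.
The number $\chi(L,\cO_x\otimes\varrho)$ is an inner product of characters of $\Gamma_x$, and only the identity element contributes for $L=\gamma_t$. Thus
\begin{equation}\label{eq:point}
Z_t(\cO_x\otimes\varrho)=\dim\varrho/|\Gamma_x|.
\end{equation}

\subsection{Stability conditions}

We consider stability conditions $\sigma=(Z,\cP)$ in the sense of \cite{Br07}, with $Z$ factoring through a normed lattice of finite rank.
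We always require a \textit{support constant}, that is, a number $\kappa$ with $\|E\|\le\kappa|Z(E)|$ for all semistable $E$.
The mass $m_\sigma(E)$ is the sum of $|Z|$ over the Harder--Narasimhan (HN) factors of $E$.
It is subadditive on exact triangles \cite{Ik}.
The map $\sigma\mapsto Z$ is a local homeomorphism from a Hausdorff space.
So two continuous lifts of a connected family of central charges coincide if they agree at one point. We call this \textit{uniqueness of lifts}.

\begin{thm}[{\cite{Br07}, \cite[Proposition A.5]{BMS}, \cite{Bay}}]\label{thm:deform}
Let $q$ be a real quadratic form which is non-negative on $\sigma$-semistable objects.
Any path starting at $Z$, through central charges whose kernels are negative definite for $q$, lifts to a path starting at $\sigma$.
Along the lift, $q$ remains non-negative on semistable objects.
\end{thm}

Taking $q=\kappa^2|Z|^2-\|\cdot\|^2$ shows that the ball of radius $1/\kappa$ around $Z$ lifts.
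Near its centre, the slicing moves by $O(\kappa\|Z'-Z\|)$ \cite[Theorem 7.1]{Br07}.

\begin{lemma}\label{lem:rates}
Let $\sigma_x=(Z_x,\cP_x)$, for $x\in[0,1]$, be a continuous path with $Z_x$ continuously differentiable.
Suppose that for all $x$ and all $\sigma_x$-semistable $E$, the ratio $w=\dot Z_x(E)/Z_x(E)$ satisfies $|w|\le c$ and $\pi c_-\le\Im w\le\pi c_+$.
Then
\[
e^{-c}m_{\sigma_0}\le m_{\sigma_1}\le e^cm_{\sigma_0},\qquad
\cP_0(\phi)\subset\cP_1([\phi+c_-,\phi+c_+]).
\]
\end{lemma}
\begin{proof}
Let $E\in\cP_x(\phi)$ and let $\delta>0$ be small.
The support constants are bounded along the path, so the following estimates are uniform in $x$ and $E$.
We have $Z_{x+\delta}(E)=Z_x(E)(1+w\delta+o(\delta))$.
The $\sigma_{x+\delta}$-factors of $E$ have phases $\phi+O(\delta)$, so
\[
m_{\sigma_{x+\delta}}(E)\le(1+c\delta+o(\delta))\,m_{\sigma_x}(E).
\]
By subadditivity the same holds for all objects.

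The first $\sigma_{x+\delta}$-factor of $E$ is a subobject of $E$ in $\cP_x((\phi-\frac12,\phi+\frac12])$.
Its $\sigma_x$-factors therefore have phases at most $\phi$.
Applying the first estimate to them, its $\sigma_{x+\delta}$-phase is at most $\phi+c_+\delta+o(\delta)$.
The last factor is treated dually.
Now subdivide the interval, and reverse the path for the lower bound on the mass.
\end{proof}

If $\kappa$ is a support constant for $\sigma_0$ with respect to \textit{any} lattice, then $\|E\|\le\kappa m_{\sigma_0}(E)$ for all $E$.
So $e^c\kappa$ is a support constant for $\sigma_1$ with respect to that lattice.
By Theorem \ref{thm:deform}, the lift of a path can thus be continued for as long as $w$ stays bounded.

\begin{thm}[{\cite[Theorem 2.1.2, Corollary 2.2.2]{Pol}}]\label{thm:induce}
Let $F:D_{qc}(Y_1)\to D_{qc}(Y_2)$ be a conservative exact functor which preserves coproducts and has a left adjoint $F^L$, with $Y_2$ smooth.
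Let $\cP$ be a slicing of $D^b(Y_2)$.
Suppose that $FF^L\cP(\phi)$ lies in the closure of $\cP(\ge\phi)$ under coproducts and extensions, for every $\phi$.
Then the categories $F^{-1}\cP(\phi)$ form a slicing of $F^{-1}D^b(Y_2)$.
\end{thm}

In \cite{Pol} it is also assumed that $FF^L$ preserves $D^b(Y_2)$.
The proof only uses the condition above, which is what makes $F$ exact for the t-structures on the unbounded categories.

\subsection{Reduction modulo $p$}\label{sec:modp}

The pair $(G,V)$ is defined over $\ZZ$.
After inverting finitely many primes, $X$ is a smooth tame Deligne--Mumford stack with flat coarse space $Y$.
There are finitely many alcoves up to translation, so we may also assume that each $L_C$ is a tilting bundle, and that the $S_\mu$ are defined over the base.
Thus for $p\gg0$ and any algebraically closed field of characteristic $p$, we have hearts $\cA_C\subset\cD(X)$ as before.
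The group $K_0\cD(X)$ and its pairing with $R(G)$ are independent of the field, and hence so are $\cK$ and $Z_t$.
Formula \eqref{eq:point} persists, using Brauer characters.
The decomposition $V=U\oplus\fh$, the symplectic form and an isomorphism $\fh\cong\fh^*$ all exist over $k=\overline{\mathbb F}_p$ for $p\gg0$.

We call a $G$-module depending on $p$ \textit{small} if, after twisting by a character of $G$, its weights lie in a bounded set independent of $p$.
For $p\gg0$ a small module is a direct sum of simple Weyl modules \cite[II.5.6]{Jan}.
The algebra $k[V]$ has a good filtration for $p\gg0$ \cite[4.3]{AJ}.
By \cite[II.4.13]{Jan} we obtain
\begin{equation}\label{eq:acyclic}
H^{>0}(G,L\otimes k[V])=0\qquad\text{for $L$ small and $p\gg0$}.
\end{equation}

\section{Stability conditions at large volume}\label{sec:large}

This section follows the method of Li \cite{Li,LLL}.
We need independent parameters for several line bundles, and estimates that are uniform in $p$, so we give the argument.
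Li starts from the stability conditions of \cite{Liu} on powers of an elliptic curve.
We work directly on $(\PP^1)^n$, starting from an algebraic heart; compare \cite{LLL}, where Li's family is shown to meet such a heart.

\subsection{Products of projective lines}

\begin{lemma}\label{lem:halfplane}
Let $\sigma=(Z,\cP)$ be a stability condition.
Let $Z'$ be a homomorphism on its lattice such that $Z'(E)/Z(E)$ is real for every semistable $E$.
Then $Z_z=Z+zZ'$ lifts to a continuous family $\sigma_z$ on $\HH\cup\{0\}$ with $\sigma_0=\sigma$.
For every $\sigma_z$-semistable $E$, the ratio $w=Z'(E)/Z_z(E)$ satisfies
\begin{equation}\label{eq:disc}
\Im w+\Im z\,|w|^2\le0.
\end{equation}
Every $\sigma$-stable object is $\sigma_z$-semistable for all $z$.
\end{lemma}
\begin{proof}
Put $q=-\Im(Z'\overline Z)$.
Then \eqref{eq:disc} says that $q(E)\ge0$, and on $\ker Z_z$ we have $q=-\Im z\,|Z'|^2\le0$.
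Suppose that $q\ge0$ on $\sigma_z$-semistable objects, as is the case for $z=0$, and let $\kappa$ be a support constant for $\sigma_z$.
For $\epsilon>0$ the form
\[
q+\epsilon(\kappa^2|Z_z|^2-\|\cdot\|^2)
\]
is non-negative on these objects.
It is negative definite on $\ker Z_{z'}$ whenever $\Im z'\ge0$ and $\|Z_{z'}-Z_z\|<1/\kappa$.
Apply Theorem \ref{thm:deform} and let $\epsilon\to0$.
This shows that \eqref{eq:disc} propagates along any lifted path.
It implies $|w|\le1/\Im z$, so every path from $0$ into $\HH$ lifts by Lemma \ref{lem:rates}.
As $\HH$ is simply connected, we obtain the family.

Let $E$ be $\sigma$-stable.
The set of $z\in\HH$ at which $E$ is semistable is closed and non-empty.
At such a point $w(E)$ lies on the boundary of the disc \eqref{eq:disc}, since $q(E)=0$.
It is also a convex combination of the values of $w$ on the stable factors of $E$, so these values are all equal.
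For nearby $z$ the factors therefore remain stable with a common phase.
Hence the set is also open.
\end{proof}

\begin{prop}\label{prop:lines}
Let $Q=(\PP^1)^n$ over an algebraically closed field, and let $\mathbb D=\HH\cup(0,1)$.
There is a continuous family of stability conditions $\tau_s$ on $D^b(Q)$, for $s\in\mathbb D^n$, with lattice $K_0(Q)$ and central charge $\chi(\cO(s),-)$, such that:
\begin{enumerate}[(1)]
\item it is equivariant under permutations, and $\tau_{s+e_i}=\tau_s\otimes\cO(e_i)$ if $s_i\in\HH$;
\item if $s_i\in\HH$ and $E$ is semistable, then $w_i=\partial_{s_i}\log\chi(\cO(s),E)$ satisfies $\Im w_i\le0$ and $|w_i|\le1/\Im s_i$;
\item $\cO$ is semistable of phase $\frac1\pi\sum_i\arg(1-s_i)$.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $n$, starting from a point.
Let $\tau_{s'}=(Z,\cP)$ be the stability condition on the first $n-1$ factors.
For $E\in D^b(Q)$, let $E_0$ and $E_1$ be the pushforwards of $E$ and $E(-e_n)$ to these factors.
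Theorem \ref{thm:induce} applies to $E\mapsto(E_0,E_1)$, since the composite with the left adjoint is $(F_0,F_1)\mapsto(F_0\oplus F_1^{\oplus2},F_1)$.
So the conditions $E_0,E_1\in\cP(\phi)$ define a slicing.
For $s_n\in(0,1)$ it gives a stability condition with central charge
\[
\chi(\cO(s),E)=(1-s_n)Z(E_0)+s_nZ(E_1).
\]
On semistable objects, the logarithmic derivative in $s_n$ is real.
Lemma \ref{lem:halfplane} extends the family to $s_n\in\mathbb D$, and gives (2) for $i=n$.
The family is jointly continuous in $s$, because lifts of paths through a separated local homeomorphism depend continuously on the path whenever they exist.

For $s\in(0,1)^n$, the objects of phase $0$ form the heart defined by the tilting bundle $\bigoplus_{a\in\{0,1\}^n}\cO(a)$.
This is symmetric, so uniqueness of lifts gives equivariance under permutations, and hence (2) for all $i$.
For $n=1$ and $s\in\HH$, uniqueness of lifts shows that $\tau_s$ is slope stability, so $\tau_{s+1}=\tau_s\otimes\cO(1)$.
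The inductive step commutes with tensoring by $\cO(e_1)$, and symmetry gives the rest of (1).

Finally, if $F$ is a $\tau_{s'}$-stable factor of the structure sheaf, then $F\boxtimes\cO$ is stable for $s_n\in(0,1)$.
It stays semistable by Lemma \ref{lem:halfplane}, and its phase is determined by continuity. This proves (3).
\end{proof}

\subsection{The coarse space}

Choose characters $\ell_1,\dots,\ell_r$ which generate the cone $\overline\fc$, with $\ell_1\in\fc$.
After passing to multiples, they descend to globally generated line bundles on $Y$, with $\ell_1$ very ample over $Y_0$.
We obtain a closed embedding and an affine morphism
\[
Y\hookrightarrow\mathbb A^m\times\PP,\qquad f:Y\to\PP:=\prod_{j=1}^r\PP^{n_j},
\]
where we may take $n_j\ge1$.
Put $t(u)=\sum_ju_j\ell_j$ for $u\in\CC^r$, so that $f^*\cO(a)$ is the line bundle of the character $t(a)$.
Let $\cD(Y)\subset D^b(Y)$ consist of the objects supported on the central fibre.

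\begin{prop}\label{prop:large}
There are $y_0>0$ and finitely many rational numbers $c_b$, indexed by $b\in\ZZ^r$ and summing to $1$, with the following property.
For $p\gg0$ there is a continuous family of stability conditions $\tau_s$ on $\cD(Y_k)$, defined when all $\Im s_j\ge y_0$, with lattice $K_0(\PP)$, such that:
\begin{enumerate}[(1)]
\item the central charge is $F\mapsto\sum_bc_b\,\chi(\cO(s+b),f_*F)$;
\item on semistable objects, its logarithmic derivatives satisfy $\Im w_j\le0$ and $|w_j|\le n_j/\Im s_j$;
\item sheaves of finite length are semistable of phase $0$;
\item if $F$ is semistable of phase $\phi$ and $\Hom(f^*\cO(a),F)\ne0$, then
\[
\sum_j\frac{n_j}\pi\arg(a_j+1-s_j)\;\le\;\phi\;\le\;\sum_j\frac{n_j}\pi\bigl(\pi+\arg(a_j-n_j-s_j)\bigr).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $n=\sum n_j$ and let $g:Q=(\PP^1)^n\to\PP$ be the quotient by $\prod_j\mathfrak S_{n_j}$.
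Use Proposition \ref{prop:lines}, with the parameter $s_j\in\HH$ repeated $n_j$ times.
Applying Lemma \ref{lem:rates} to the segment from $s-e_i$ to $s$ gives, on $Q$,
\begin{equation}\label{eq:bayer}
\cP_s(\phi)\otimes\cO(-e_i)\subset\cP_s\bigl([\phi-\tfrac1{\pi\Im s_i},\phi]\bigr).
\end{equation}
For any $a$, a skyscraper sheaf on $Q$ is an iterated extension of the objects $\cO(a-\sum_{i\in J}e_i)[|J|]$, with $J\subset\{1,\dots,n\}$.
Letting all the $a_i$ tend to $+\infty$, and then to $-\infty$, shows that it is semistable of phase $0$.

The object $g^*g_*E$ is an iterated extension of permutations of $E$, twisted by line bundles $\cO(-a)$ with $a\ge0$ \cite[\S4]{Li}.
To see this in any characteristic, view $Q\times_\PP Q$, one block at a time, as the scheme of orderings $(y_i)$ of a divisor $\sum x_i$ on $\PP^1$.
The locus of $y_1$ is the union of the divisors $\{y_1=x_i\}$.
Its structure sheaf is filtered by the sheaves $\cO_{\{y_1=x_i\}}(-\sum_{i'<i}\{y_1=x_{i'}\})$.
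The scheme of orderings is flat over this locus, and we can repeat the argument with the remaining points.

By \eqref{eq:bayer} and symmetry, $g^*g_*$ preserves $\cP_s(<\phi)$.
Its left adjoint thus preserves $\cP_s(\ge\phi)$, and Theorem \ref{thm:induce} applies to $g^*$.
This gives stability conditions on $\PP$.
Dividing the central charge by $\deg g$, and expanding $[g_*\cO_Q]$ in line bundles, puts it in the form (1).
Properties (2) and (3) are inherited from $Q$.
The bundle $\cO(a)$ is semistable, with phase the left hand side of (4).
So (4) holds on $\PP$, the upper bound coming from Serre duality.

In characteristic zero, choose a finite resolution of $\cO_Y$ on $\mathbb A^m\times\PP$ which begins with $\cO$ and continues with sums of line bundles $\cO(-a)$, $a\ge0$.
It remains a resolution for $p\gg0$.
Hence $f_*f^*F$ is built from coproducts of copies of $F$ and of $F(-a)[i]$, where $i\ge1$ and $a$ lies in a finite set independent of $p$.
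Choose $y_0$ with $\sum_ja_jn_j\le\pi y_0$ for all these $a$.
By \eqref{eq:bayer}, Theorem \ref{thm:induce} applies to $f_*$.
The category $f_*^{-1}D^b(\PP)$ consists of the coherent complexes with proper support, and $\cD(Y_k)$ is a direct factor of it.
All the properties pass to this factor.
\end{proof}

\section{Windows and the Steinberg block}\label{sec:steinberg}

Throughout this section $p\gg0$ and $k=\overline{\mathbb F}_p$.
Let $K$ be an algebraic closure of $k(\!(\hbar)\!)$.
Let $R$ denote the ring of integers of a finite subextension, with uniformiser $\varpi$.

\subsection{Quantisation}\label{sec:quant}

Let $A$ be the $R$-algebra generated by $U^*$ and $\fh$, which commute with each other, subject to
\[
uu'-u'u=\hbar\,\omega(u,u'),\qquad xx'-x'x=\hbar\,[x,x'].
\]
Here $\omega$ is the symplectic form.
This is a flat $G$-equivariant deformation of $k[V]$.
It is free of finite rank over its $p$-centre $\fZ=R[V^{(1)}]$, which is generated by the elements $u^p$ and $x^p-\hbar^{p-1}x^{[p]}$.
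The group $G$ acts on $\fZ$ through $G^{(1)}=G/G_1$, where $G_1$ is the Frobenius kernel.
Since $(G,V)$ is defined over $\mathbb F_p$, we identify $(G^{(1)},V^{(1)})$ with $(G,V)$, and likewise their GIT quotients.

Let $\fn\subset\fZ$ be the ideal of the origin, let $\fm=\fn^G$, and let $B$ be the $\fm$-adic completion of $\fZ^G$.
This is a complete local ring with $B/\fm=R$.
Let $Y_B=Y^{(1)}\times_{Y_0^{(1)}}\Spec B$, which is projective over $B$.
Let $\cQ$ be the category of $G$-equivariant coherent sheaves of $A$-modules on the semistable locus of $\Spec(\fZ\otimes_{\fZ^G}B)$.
Its objects killed by $\varpi$ are the coherent sheaves on $X_k$, after completing $Y_0$ at the origin.
For a $G$-module $L$, the object $A_L:=A\otimes L$ deforms the bundle $L$.

Taking invariants is an exact functor from $\cQ$ to coherent sheaves on $Y_B$.
Indeed, its higher derived functors are coherent by \cite[Theorem 10.5]{vdK}, which says that the cohomology groups of a finite equivariant module are finite over the ring of invariants.
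They vanish on $\varpi$-torsion objects because $X_k$ is tame, and then on flat objects by Nakayama's lemma.

Thus $\cO_\hbar:=A^G$ is a coherent sheaf of algebras on $Y_B$, flat over $R$, whose reduction is $\cO_Y$ pushed forward along Frobenius.
For $a\in\ZZ^r$, the module $\cO_\hbar(a):=(A_{t(a)})^G$ is a flat deformation of $f^*\cO(a)$.
It is therefore locally free of rank one over $\cO_\hbar$.

\subsection{The Steinberg block}

We now extend scalars to $K$.
A hat denotes base change to the $\fm$-adic completion of $\fZ_K^G$.
Every non-empty closed $G$-stable subset of $\Spec\hat\fZ$ contains the origin.
So an open $G$-invariant condition holds everywhere once it holds at the origin.

Let $\St=L((p-1)\rho)$ be the Steinberg module.
It is simple and projective over $G_1$ \cite[II.10.2]{Jan}, so $\End(\St)$ is a block of the restricted enveloping algebra $u(\fg)$.

The fibre $A/\fn A$ is the tensor product of $u(\fh)$ with the restricted Weyl algebra, which is a matrix algebra.
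The action of the simply connected group $Sp(U)$ on this matrix algebra lifts to its simple module, a ring of truncated polynomials.
Let $\Osc$ be the tensor product of this simple module with the Steinberg module of $H$.
Then $\Osc$ is a $G$-module, and $\End(\Osc)$ is equivariantly a block of $A/\fn A$.
The characters are
\begin{equation}\label{eq:chars}
\ch\Osc=\prod_{\beta\in\Psi^+}\frac{\sinh(p\beta/2)}{\sinh(\beta/2)},\qquad
\ch\St=\prod_{\alpha\in\Phi^+}\frac{\sinh(p\alpha/2)}{\sinh(\alpha/2)},
\end{equation}
where a zero weight contributes a factor $p$.
For a $G$-module $L$ define
\[
\Theta(L):=\Hom_{G_1}(\Osc\otimes\St,L),
\]
regarded as a module for $G^{(1)}\cong G$.
The functor $\Theta$ is exact, and $\Theta(L\otimes p\lambda)=\Theta(L)\otimes\lambda$ for characters $\lambda$.

\begin{lemma}\label{lem:weights}
Suppose the weights of $L$ lie in $\theta+\nab$, where $\theta/p$ belongs to an alcove $C$.
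Then $\Theta(L)$ is a direct sum of modules $L(\mu)$ with $\mu\in W_C$.
In particular this holds for $\Theta(\lambda)$ if $\lambda/p\in C$.
\end{lemma}
\begin{proof}
If $L(\mu)$ is a composition factor of $\Theta(L)$, then $(p-1)\rho+p\mu$ is a weight of $\Osc^*\otimes L$.
On the weights of $\Osc^*$, a dominant cocharacter $\nu$ is at most $(p-1)(\eta_\nu/2+\langle\nu,\rho\rangle)$.
Hence $\langle\nu,p\mu-\theta\rangle\le p\eta_\nu/2$.
As $\mu$ is dominant, this inequality follows for all $\nu$, so $\mu\in W_C$.
In particular $\Theta(L)$ is small, and so semisimple.
For the last statement, note that $0\in\nab$, since $\nab$ is non-empty, convex and symmetric.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $\cV$ be a $G^{(1)}$-equivariant vector bundle on $\Spec\hat\fZ$ whose fibre $\cV_0$ at the origin is small.
Then every invariant vector in $\cV_0$ extends to an invariant section of $\cV$.
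\end{lemma}
\begin{proof}
We show that $H^1(G^{(1)},\fn\cV)=0$.
Consider $N=\bigoplus_{i\in\ZZ}\fn^{\max(i,1)}\cV z^{-i}$, which is a finite module over the Rees algebra $\bigoplus_{i\in\ZZ}\fn^{\max(i,0)}z^{-i}$.
Multiplication by $z$ is injective on $N$.
Its cokernel is a summand of $\cV_0\otimes K[V^{(1)}]$, so has no higher cohomology by \eqref{eq:acyclic}.
Thus $z$ is surjective on $H^1(G^{(1)},N)$.
This is a finite graded module over the invariants of the Rees algebra \cite[Theorem 10.5]{vdK}.
It is therefore killed by an invariant element $1-za$ of degree zero.
Such an element lies in $1+\fm$ and is a unit.
So $H^1(G^{(1)},N)=0$, and we take the part of degree zero.
\end{proof}

\begin{prop}\label{prop:block}
The category of $G$-equivariant $\hat A$-modules has a direct factor, cut out by a central idempotent $e$, containing an object $\cE$ with the following properties.
\begin{enumerate}[(1)]
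\item The functor $\cE\otimes_{\hat\fZ}-$ is an equivalence from $G^{(1)}$-equivariant $\hat\fZ$-modules to this factor.
\item Under this equivalence, $e\hat A_L$ corresponds to a vector bundle $\cV_L$ whose fibre at the origin is $\Theta(L)$.
\item If $\Theta(L)$ is small then $\cV_L\cong\Theta(L)\otimes\hat\fZ$.
\end{enumerate}
\end{prop}
\begin{proof}
An equivariant $A$-module is a module over the smash product $A^\#=A\#u(\fg)$, which is a finite free $\fZ$-algebra.
Its fibre at the origin has the factor $\End(\Osc)\#u(\fg)\cong\End(\Osc)\otimes u(\fg)$, and hence the block $\End(\Osc\otimes\St)$.

By M\"uller's theorem \cite[III.9.2]{BG}, the blocks of this fibre correspond to the maximal ideals of the centre of $A^\#$ lying over $\fn$.
These are fixed by the connected group $G$.
They are thus distinct closed orbits, and so are separated by invariant central elements.
The invariant central elements form a finite $\fZ^G$-algebra, which becomes a product of local rings on completion.
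We obtain an invariant central idempotent $e\in\hat A^\#$ such that $e\hat A^\#$ has fibre $\End(\Osc\otimes\St)$ at the origin.
This algebra is projective over $\hat\fZ$ and Azumaya at the origin, so it is Azumaya everywhere.

Each $e\hat A_L$ is projective over $\hat\fZ$, hence over $e\hat A^\#$.
Its fibre at the origin is $\Osc\otimes\St\otimes\Theta(L)$.
Take $L=\Osc\otimes\St$.
Then $\Theta(L)=\End_{G_1}(\Osc\otimes\St)$ is small by \eqref{eq:chars}, and the identity spans a trivial summand.
Apply Lemma \ref{lem:lift} to $\End_{\hat A^\#}(e\hat A_L)$, whose fibre is $\End(\Theta(L))$.
The invariants of this algebra are finite over a complete local ring, so the projection onto the trivial summand lifts to an invariant idempotent.
Let $\cE$ be its image.

The fibre of $\cE$ at the origin is $\Osc\otimes\St$.
So $e\hat A^\#\to\End_{\hat\fZ}(\cE)$ is an isomorphism there, and hence everywhere.
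Morita theory gives (1) and (2).
For (3), apply Lemma \ref{lem:lift} to $\Theta(L)^*\otimes\cV_L$ to extend the identity of $\Theta(L)$.
\end{proof}

We call this factor the \textit{Steinberg block}.
The equivalence is $\hat\fZ$-linear, so it restricts to the semistable locus.

\subsection{Asymptotics}

Put $d=|\Psi^+|-|\Phi^+|-\rk G$.

\begin{prop}\label{prop:asymp}
The operator $\Theta$ on $R(G)_\CC$ descends to $\cK$, where it satisfies:
\begin{enumerate}[(1)]
\item $\Theta(\gamma_{pt})=p^d\gamma_t$;
\item $p^{-d}\,\Theta(L\otimes\lambda)=\dim L\cdot\gamma_{\lambda/p}+O(1/p)$, for fixed $L$ and bounded $\lambda/p$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E\in\cD(X_K)$ be a sheaf.
It lives on a thickening $\Spec\fZ/\fm^i\fZ$ of the nullcone, on which the monoid $\mathbb A^1$ acts by scaling.
This action degenerates $\cV_L$ to the bundle $\Theta(L)$.
Since $E$ has proper support in $X_K$, we get $\chi(\cV_L,E)=\chi(\Theta(L),E)$ for every $L$.
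On the other hand, for a suitable $R$ the object $\cE\otimes E$ has an $R$-flat model in $\cQ$.
Let $F\in\cD(X_k)$ be its reduction.
By constancy of the Euler characteristic,
\[
\chi(L,F)=\chi(A_L,\cE\otimes E)=\chi(\Theta(L),E).
\]
Hence $\Theta(I)\subset I$.

Next we claim that for regular $g\in T(\CC)$,
\begin{equation}\label{eq:roots}
\ch\Theta(L)(g)=p^{-\rk G}\sum_{h^p=g}\frac{\ch L(h)\,\ch\Osc(h)}{\ch\St(h)}.
\end{equation}
Let $\Delta$ be the Weyl denominator and let $N=\Osc^*\otimes L$.
We have $\ch\St(h)=\Delta(h^p)/\Delta(h)$.
So the claim is that $\Delta\cdot\ch\Hom_{G_1}(\St,N)$ is obtained from $\Delta\cdot\ch N$ by keeping the exponents in $p(M+\rho)$ and dividing them by $p$.
By additivity it suffices to check this when $N$ is an induced module $H^0(\xi)$.
If $\xi=(p-1)\rho+p\mu$, then $H^0(\xi)$ is the tensor product of $\St$ with the Frobenius twist of $H^0(\mu)$ \cite[II.3.19]{Jan}, and the claim holds.
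For other $\xi$ both sides vanish, by the linkage principle \cite[II.6.17]{Jan}.

Since $p\gg0$, every $g\in\Sigma$ has a unique $p$-th root $g^{1/p}$ in $\Sigma$.
It generates the same cyclic group as $g$, and $\ch\St$ does not vanish on $\Sigma$.
Modulo $I$ we may therefore replace $L$ by $\St\cdot L'$, where $L'\in R(G)_\CC$ is chosen as follows.
It agrees with $\ch L/\ch\St$ to high order along $\Sigma$, and vanishes to high order at all other $p$-th roots of elements of $\Sigma$.
Only one term of \eqref{eq:roots} then survives in $\cK$.
Thus $\Theta(L)$ is represented near $g\in\Sigma$ by
\begin{equation}\label{eq:branch}
ge^x\longmapsto p^{-\rk G}\,\frac{\ch L\cdot\ch\Osc}{\ch\St}\bigl(g^{1/p}e^{x/p}\bigr).
\end{equation}
Now $\sinh(z/2)/\sinh(z/2p)=p\shc(z)/\shc(z/p)$.
This gives (1), and also the part of (2) at $g=1$.

Let $g\ne1$, and let $x$ lie in a small fixed neighbourhood of $0$.
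In \eqref{eq:branch}, a weight $\beta$ contributes $O(p)$ if $\beta(g)=1$ and $O(1)$ otherwise.
A root $\alpha$ contributes $O(1/p)$ if $\alpha(g)=1$ and $O(1)$ otherwise.
So for $L\otimes\lambda$ the function \eqref{eq:branch}, together with its jets, is $O(p^{d-c/2})$, where
\[
c=\dim(V/V^g)-\dim(\fg/\fg^g).
\]
This even number is the codimension of the fixed space of $g$ in a tangent space of $X$.
It is positive because the generic stabiliser is trivial.
\end{proof}

\begin{cor}\label{cor:asymp}
\begin{enumerate}[(1)]
\item For $\mu\in W_C$, the polynomial $Z_t(S_\mu)$ is non-negative on $C$ and independent of the chamber $\fc$.
\item Fix $L\ne0$. For $p\gg0$ and every $\lambda$, the bundle $\Theta(L\otimes\lambda)$ is a generating sheaf near the central fibre of $X_K$. That is, it contains every irreducible representation of every stabiliser there.
\end{enumerate}
\end{cor}
\begin{proof}
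Let $\lambda/p$ tend to $\theta\in C$.
By Lemma \ref{lem:weights} and Proposition \ref{prop:asymp}, $Z_\theta(S_\mu)$ is the limit of $p^{-d}$ times the multiplicity of $L(\mu)$ in $\Theta(\lambda)$.
This proves (1).

For (2) we may assume that $\lambda/p$ is bounded.
The classes of the simple sheaves are bounded, since their coordinates lie between $0$ and $\dim L(\mu)$.
The orders of the stabilisers are also bounded.
So \eqref{eq:point} and Proposition \ref{prop:asymp} give $\chi(\Theta(L\otimes\lambda),\cO_x\otimes\varrho)>0$ for $p\gg0$.
\end{proof}

\begin{prop}\label{prop:nonzero}
For every simple object $S\in\cA_C$, the polynomial $Z_t(S)$ is not identically zero.
\end{prop}
\begin{proof}
Fix a point $\theta'$ of some alcove $C'$.
By \eqref{eq:point} we have $\gamma_{\theta'}\ne0$, so there is $\mu_0\in W_{C'}$ with $Z_{\theta'}(S_{\mu_0})>0$.
Put $L=L(\mu_0)$ and $\ell=\ell_1$, and fix $c>\dim X$.
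Starting from $N_0=\cO_Y$, choose exact sequences of vector bundles on $Y$
\[
0\to N_i\to\cO_Y(-a_i\ell)^{\oplus b_i}\to N_{i-1}\to0,\qquad 1\le i\le c,
\]
with $0<a_1<\dots<a_c$ and $H^1(X,\End L\otimes N_{i-1}(a_i\ell))=0$.
These choices are made in characteristic zero and persist for $p\gg0$.

For any character $\lambda$, pull the sequences back to $X_k$ and tensor them with $L\otimes\lambda$.
By the vanishing of $H^1$ and Nakayama's lemma, the surjections lift one at a time to $\cQ$, starting from $A_{L\otimes\lambda}$.
Now pass to the Steinberg block, and write $\Theta_\lambda=\Theta(L\otimes\lambda)$.
On $X_K$, after completing the base, we obtain an exact sequence of vector bundles
\[
0\to N\to\Theta_{\lambda-a_c\ell}^{\oplus b_c}\to\dots\to\Theta_{\lambda-a_1\ell}^{\oplus b_1}\to\Theta_\lambda\to0.
\]
Since $\Ext^c(\Theta_\lambda,N)=0$, the bundle $\Theta_\lambda$ lies in the thick subcategory generated by the $\Theta_{\lambda-a\ell}$ with $1\le a\le a_c$.

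Suppose that $Z_t(S)$ vanishes identically.
As $a_c$ is independent of $p$, for large $p$ we can choose $\lambda$ such that $(\theta'+\lambda')/p\in C$ for each $\lambda'=\lambda-a\ell$ with $1\le a\le a_c$.
Multiply \eqref{eq:expand} for $C'$ by $\lambda'$, apply $\Theta$, and pair with $S$. This gives
\[
0=p^dZ_{(\theta'+\lambda')/p}(S)=\sum_{\mu\in W_{C'}}Z_{\theta'}(S_\mu)\,\chi\bigl(\Theta(L(\mu)\otimes\lambda'),S\bigr).
\]
By Lemma \ref{lem:weights}, each $\RHom(\Theta(L(\mu)\otimes\lambda'),S)$ is concentrated in degree zero.
So all terms are non-negative, and $\RHom(\Theta_{\lambda'},S)=0$ for these $\lambda'$.
By the previous paragraph and induction, $\RHom(\Theta_{\lambda+a\ell},S)=0$ for all $a\ge0$.
In particular $\RHom(\Theta_\lambda\otimes a\ell,S)=0$ for all $a\ge0$.
But $\Theta_\lambda$ is a generating sheaf and $\ell$ is very ample on $Y$, so $S=0$. This is a contradiction.
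\end{proof}

\section{Stability conditions over the SKMS}\label{sec:skms}

\subsection{Rescaling}

Write $\cD_p=\cD(X_K)$, where $K$ is the field of characteristic $p$ used above.

\begin{prop}\label{prop:rescale}
For $p\gg0$ there is a continuous family of stability conditions $\sigma^p_u=(Z^p_u,\cP^p_u)$ on $\cD_p$, defined when all $\Im u_j\ge y_0/p$, with lattice $K_0(\PP)$, such that:
\begin{enumerate}[(1)]
\item the $Z^p_u$ are polynomials in $u$ of bounded degree, which converge to $Z_{t(u)}$ as $p\to\infty$;
\item on semistable objects, $w_j=\partial_{u_j}\log Z^p_u$ satisfies $\Im w_j\le0$ and $|w_j|\le n_j/\Im u_j$;
\item sheaves of finite length are semistable of phase $0$;
\item if $u^0\in\RR^r$ and $t(u^0)$ lies in an alcove $C$, then there are a constant $c$ and a neighbourhood of $u^0$, both independent of $p$, on which for $p\gg0$
\[
\cA_C=\cP^p_u\bigl((-\tfrac12,\tfrac12]\bigr)=\cP^p_u([-cy,cy]),\qquad y=\max_j\Im u_j.
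\]
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{prop:block}, over $K$ and near the central fibre, the algebra $e\cO_\hbar$ is the pushforward to the coarse space of the endomorphism algebra of $\Theta(0)$, up to taking opposites.
Here $0$ is the trivial character.
By Corollary \ref{cor:asymp}(2), $\Theta(0)$ is a generating sheaf.
Hence $E\mapsto(\cE\otimes E)^G$ identifies $\cD_p$ with a direct factor of the bounded derived category of $\fm$-power torsion coherent $\cO_\hbar\otimes K$-modules.
Under this identification,
\begin{equation}\label{eq:twist}
\RHom(\cO_\hbar(a),-)=\RHom(\Theta(t(a)),-).
\end{equation}

Apply Proposition \ref{prop:generic} to $\cO_\hbar$ and the stability condition $\tau_{pu}$ of Proposition \ref{prop:large}.
The construction is compatible with enlarging $R$, since this does not change the reduction of a model.
It therefore gives a stability condition over $K$.
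Restrict it to $\cD_p$ and multiply the central charge by $p^{-d}$.
This defines $\sigma^p_u$.
Every semistable object has a model whose reduction is $\tau_{pu}$-semistable of the same phase, which gives (2).
A sheaf of finite length has a flat model whose reduction has finite length, which gives (3).

By \eqref{eq:twist}, the value of the polynomial $Z^p_u(E)$ at $u=a/p$ is
\[
p^{-d}\sum_bc_b\,\chi\bigl(\Theta(t(a+b)),E\bigr).
\]
For bounded $u$ this is $Z_{t(u)}(E)+O(1/p)$ by Proposition \ref{prop:asymp}.
The degree is at most $\dim\PP$, so (1) follows by interpolation.

For (4), choose $u^\pm\in\RR^r$ with $u^-_j<u^0_j<u^+_j$ for all $j$ and $t(u^\pm)\in C$.
By Proposition \ref{prop:nonzero} we can arrange that $Z_{t(u^\pm)}(S)>0$ for all simple objects $S\in\cA_C$.
Put $a^\pm=\lfloor pu^\pm\rfloor$.
By Lemma \ref{lem:weights} and Proposition \ref{prop:asymp}, for $p\gg0$ the irreducible summands of $\Theta(t(a^\pm))$ are exactly the $L(\mu)$ with $\mu\in W_C$.

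Let $E$ be $\sigma^p_u$-semistable of phase $\phi$, with semistable reduction $F$.
Suppose that its $i$-th cohomology with respect to $\cA_C$ is non-zero.
Then $\Hom(\Theta(t(a^\pm)),E[i])\ne0$ for both signs.
By \eqref{eq:twist} and semicontinuity, $\Hom(f^*\cO(a^\pm),F[i])\ne0$.
In Proposition \ref{prop:large}(4) with $s=pu$, use the lower bound for $a^+$ and the upper bound for $a^-$.
For $u$ near $u^0$, the numbers $\pm(a^\pm_j-p\Re u_j)$ are bounded below by a positive multiple of $p$.
So we get $|\phi+i|\le cy$, with $c$ independent of $p$.

Shrink the neighbourhood so that $cy<\frac12$.
Then $i$ is determined by $\phi$.
In particular $\cP^p_u((-\frac12,\frac12])=\cP^p_u([-cy,cy])\subset\cA_C$.
An inclusion of bounded hearts is an equality.
\end{proof}

\subsection{Return to characteristic zero}

\begin{prop}\label{prop:limit}
There is a continuous family $\sigma_u\in\Stab\cD(X)$, for $u\in\HH^r$, with central charge $Z_{t(u)}$, which has properties (2), (3) and (4) of Proposition \ref{prop:rescale}.
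\end{prop}
\begin{proof}
We first obtain bounds which are uniform in $p$.
Fix an alcove $C$ and a point $u^0\in\RR^r$ with $t(u^0)\in C$ and all $Z_{t(u^0)}(S_\mu)>0$.
Fix $u^1\in\HH^r$ close to $u^0$.
For $p\gg0$ the heart of $\sigma^p_{u^1}$ is $\cA_C$, and the numbers $Z^p_{u^1}(S_\mu)$ converge to limits with positive real part.
So the $\sigma^p_{u^1}$-mass of an object is uniformly comparable to the total length of its $\cA_C$-cohomology.
Now apply Lemma \ref{lem:rates} to the segment from $u^1$ to $u$, using property (2).
We obtain the following, uniformly for $p\gg0$ and for $u$ in a compact subset of $\HH^r$.
\begin{enumerate}[(a)]
\item The $\sigma^p_u$-mass is comparable to the total length of the $\cA_C$-cohomology. In particular $\sigma^p_u$ has a bounded support constant for the whole Grothendieck group.
\item The slicing $\cP^p_u$ is Lipschitz in $u$, and so lies at bounded distance from $\cP^p_{u^1}$.
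\end{enumerate}

Fix a non-principal ultrafilter on the set of primes.
Limits, and the phrase `almost all', refer to it.
The ultraproduct of the fields $K$ is algebraically closed, of characteristic zero, and has the cardinality of the continuum.
We identify it with $\CC$, recalling that $X$ is defined over $\mathbb Q$.
Any finite diagram in $\cD(X)$ is defined over a finitely generated subring of $\CC$, and so specialises to $\cD_p$ for almost all $p$.
This gives an exact functor $E\mapsto(E_p)$ from $\cD(X)$ to the ultraproduct of the categories $\cD_p$.
It is bijective on the Ext groups between the $S_\mu$, and so is fully faithful.
Its image thus consists of the sequences whose $\cA_C$-cohomology has bounded total length and lies in a bounded range of degrees.

Let $E\in\cD(X)$ be non-zero.
By (a) and (b), the $\sigma^p_u$-factors of $E_p$ are bounded in number, and each of them forms a sequence of the kind just described.
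Hence the HN filtrations of the $E_p$ come from a filtration of $E$.
Define $\cP_u(\phi)$ to consist of the $E$ for which the largest and smallest phases of $E_p$ both tend to $\phi$.
Grouping together the factors with the same limiting phase gives HN filtrations.
The vanishing of morphisms from higher to lower phase follows from full faithfulness.
So $\cP_u$ is a slicing, and it is locally Lipschitz in $u$ by (b).

Let $E\in\cP_u(\phi)$.
The classes of the factors of $E_p$ are constant for almost all $p$.
By (a) and property (1), $Z_{t(u)}$ is non-zero of phase $\phi$ on each of these classes.
Each class also satisfies the support inequality and the inequalities (2), by passing to the limit.
These conditions are preserved by sums of classes of equal phase, so they hold for $E$.
Properties (3) and (4) pass directly to the limit.
\end{proof}

\begin{lemma}\label{lem:positive}
We have $Z_\theta(S)>0$ for every $\theta\in C$ and every simple object $S\in\cA_C$.
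\end{lemma}
\begin{proof}
Write $\theta=t(u^0)$ with $u^0$ real, and put $P(u)=Z_{t(u)}(S)$.
By property (4), near $u^0$ we have $|\Im P(u)|\le\tan(\pi cy)\Re P(u)$.
Let $\Im u$ tend to zero along a direction $a\in\RR^r_{>0}$.
We obtain $|\partial_aP|\le c'P$ at real points near $u^0$, for some constant $c'$.
If $P(u^0)=0$, then Gr\"onwall's inequality shows that $P$ vanishes on the line through $u^0$ in every such direction.
Then $P=0$, which contradicts Proposition \ref{prop:nonzero}.
\end{proof}

For $t$ in a complex neighbourhood of $C$, there is therefore a stability condition $\sigma^C_t$ with central charge $Z_t$ and with $\cP((-\frac12,\frac12])=\cA_C$.
It depends continuously on $t$.

\begin{lemma}\label{lem:points}
For $u\in\HH^r$, every simple sheaf in $\cD(X)$ is $\sigma_u$-stable of phase $0$.
\end{lemma}
\begin{proof}
Let $E$ be $\sigma_u$-semistable of phase $0$, and suppose that $Z_t(E)$ is independent of $t$.
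Let $E'$ be a stable factor of $E$.
The number $w_j(E)=0$ is a convex combination of the values of $w_j$ on the stable factors, so $\Im w_j(E')=0$ at $u$.
Since $E'$ remains stable nearby, we have $\Im w_j(E')\le0$ near $u$.
By the open mapping theorem $w_j(E')$ is constant.
As $Z_t(E')$ is a polynomial, it must be independent of $t$.
It follows that the set of $u$ at which $E$ is semistable of phase $0$ is open as well as closed, so it is all of $\HH^r$.

By property (4), $E$ then lies in $\cA_C$ for every alcove $C$.
Thus $\RHom(L_C\otimes\lambda,E)$ is concentrated in degree zero for every character $\lambda$.
Since $L_C$ is a generating sheaf, Serre vanishing shows that $E$ is a sheaf.
The same applies to its stable factors.
By \eqref{eq:point} and property (3), we may take $E$ to be a simple sheaf.
Its Jordan--H\"older filtration is then a filtration by subsheaves, so it is trivial.
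\end{proof}

\subsection{Gluing the chambers}\label{sec:gluing}

Every $t\in\Omega$ can be joined to an alcove in the following way.
Put $\omega=\Im t$.
The set $\Re t+\RR\omega$ is not contained in any hyperplane of $\mathcal H$, so we can choose $x\in\RR$ with $\theta=\Re t-x\omega$ in an alcove.
The segment
\begin{equation}\label{eq:segment}
\zeta\longmapsto\theta+\zeta(x+i)\omega,\qquad\zeta\in[0,1],
\end{equation}
runs from $\theta$ to $t$.
It lies in every $\Omega_\fc$ that contains $t$.

\begin{prop}\label{prop:chamber}
There is a continuous lift $\sigma^\fc:\Omega_\fc\to\Stab\cD(X_\fc)$ of $t\mapsto Z_t$, which agrees with $\sigma^C$ on every alcove $C$.
\end{prop}
\begin{proof}
The map $u\mapsto t(u)$ from $\HH^r$ onto the tube $\MW_\RR+i\fc$ is open and has convex fibres.
By uniqueness of lifts, $\sigma_u$ descends to a continuous family on the tube.
By property (4) it equals $\sigma^C_t$ at points of the tube arbitrarily close to any $\theta\in C$.
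So the two agree on the intersection of the tube with a small ball around $\theta$, as this intersection is convex.

Now let $t\in\Omega_\fc$, and choose $x$ and $\theta$ as in \eqref{eq:segment}.
Choose $\epsilon>0$ so that the point $\zeta=\epsilon$ of the segment lies in the ball around $\theta$.
For $t'$ in the tube close to $t$, consider the corresponding segment with the same $x$.
We can write $\Im t'=\sum a_j\ell_j$ with all $a_j>0$.
For $\zeta>0$ the segment then lifts to $\HH^r$ as $u_j=u_j^0+\zeta(x+i)a_j$, with $u^0$ real.
Along it, property (2) gives
\[
|\partial_\zeta\log Z(E)|\le\sum_j\frac{n_j}{\zeta a_j}\,|x+i|\,a_j=\frac{|x+i|\dim\PP}{\zeta}
\]
for all semistable $E$.
This bound does not depend on the $a_j$.
Apply Lemma \ref{lem:rates} on $[\epsilon,1]$.
We find that the support constant at $t'$ stays bounded as $t'\to t$.
By Theorem \ref{thm:deform} and uniqueness of lifts, the family extends over a ball around $t$.
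\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The local system of Theorem \ref{thm:HLS} gives a flat bundle of stability manifolds over $\Omega$.
Proposition \ref{prop:chamber} gives a continuous section of it over each of the finitely many closed sets $\Omega_\fc$.
By Corollary \ref{cor:asymp}(1), every window equivalence $\cD(X_\fc)\simeq\cD(X_{\fc'})$ identifies the two families of central charges $Z_t$.
The sections agree on each alcove $C$, where they equal $\sigma^C$.
By uniqueness of lifts along the segments \eqref{eq:segment}, they agree on all of $\Omega_\fc\cap\Omega_{\fc'}$.
They therefore glue to a continuous global section.

Tensoring by $\lambda$ takes $\sigma^C_\theta$ to $\sigma^{C+\lambda}_{\theta+\lambda}$, so the section is $\MW$-equivariant by uniqueness of lifts.
Pulling it back to $\widetilde\Omega$ gives a continuous map $\sigma$ satisfying (1), (2) and (3).
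It is holomorphic because $Z_t$ is, and it is unique by uniqueness of lifts.
Statement (4) is Lemma \ref{lem:points} for the chamber $\fc'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The assumption gives $\operatorname{Pic}X=\MW$, and Theorem \ref{thm:HLS} gives $K_0(X)_\CC=\cK$.
The determinant is thus a linear map $\cK\to\MW_\CC$.
It sends a character to its differential at $1$, so it sends $\gamma_t$ to $t$.
Hence $t\mapsto Z_t$ is an embedding, and $\Stab_\Omega\to\Omega$ is a local biholomorphism.

Consider a path in $\Stab_\Omega$ starting in the image of $\sigma$.
Its projection to $\Omega$ lifts to $\widetilde\Omega$, so by uniqueness of lifts the path stays in the image of $\sigma$.
Thus $\sigma$ maps onto $\Stab_\Omega$, and $\Stab_\Omega\to\Omega$ is a covering.
By Theorem \ref{thm:main}(3), $\pi_1(\Omega)$ acts transitively on its fibres, and the quotient of $\Stab_\Omega$ by $\pi_1(\Omega/\MW)$ is $\Omega/\MW$.
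\end{proof}

\begin{remark}
Suppose that adjacent alcoves $C$ and $C'$ give different hearts in $\cD(X)$.
Then the mass of some simple object of $\cA_C$ tends to zero along the common wall, so the family cannot be extended over it.
Indeed, otherwise all the $Z_\theta(S)$ would be positive at a general point $\theta$ of the wall.
The family $\sigma^C$ would extend over a ball around $\theta$, and uniqueness of lifts in $\Omega_\fc$ would give $\cA_C=\cA_{C'}$.
\end{remark}

\subsection{The universal flop of length $2$}

We end by returning to the example of \cite{Var}.
Here $G=GL(W)$ with $\dim W=2$, and $V=W\oplus W^*\oplus\mathfrak{sl}(W)^{\oplus2}$.
Identify $\MW_\RR$ with $\RR$ using $\det W$. Then $\mathcal H=\frac12\ZZ$.
The central fibre is a curve, so $Z_t$ is linear in $t$, and \eqref{eq:expand} becomes
\[
\gamma_t=(1-2t)[\cO]+t[W]=(1+2t)[\cO]-t[W^*].
\]
These are the expansions in the windows of the alcoves $(0,\frac12)$ and $(-\frac12,0)$.
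In the first, the simple object dual to $W$ becomes massless at $t=0$.
It is a module over the contraction algebra.
In the second, the simple object dual to $\cO$ becomes massless at $t=-\frac12$.
It is a module over the fibre algebra.
By \cite{Var}, the window shifts around these two punctures are the contraction and fibre algebra twists.
Theorem \ref{thm:main} shows that these twists are the monodromy of a family of stability conditions on the universal flop itself.

\appendix

\section{From the special fibre to the generic fibre}\label{app}

The argument here is a form of Langton's algorithm \cite{Langton}, which was adapted to stability conditions in \cite{AP}.
Deformation results in the same spirit, for families of varieties, have been announced by Li, Macr\`i, Perry, Stellari and Zhao.

Let $R$ be a complete discrete valuation ring with uniformiser $\varpi$.
Let $B$ be a complete noetherian local $R$-algebra, with an ideal $\fm$ such that $B/\fm=R$.
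Let $\cO_\hbar$ be a coherent sheaf of algebras, flat over $R$, on a proper $B$-scheme.
Write $\cD_R$ for the bounded derived category of coherent $\cO_\hbar$-modules killed by a power of $\fm$.
Write $\cD_0$ and $\cD_\eta$ for the corresponding categories on the special and generic fibres, and $i^*:\cD_R\to\cD_0$ for derived reduction.
Every object of $\cD_\eta$ has a \textit{model} in $\cD_R$, and morphisms in $\cD_\eta$ are obtained by inverting $\varpi$.
For bounded coherent complexes $E$ and $F$, the $B$-module $\Hom(E,F)$ is finite, and $\Hom(E,F)/\varpi$ embeds in $\Hom(i^*E,i^*F)$.
Hence
\begin{equation}\label{eq:nak}
\Hom(i^*E,i^*F)=0\implies\Hom(E,F)=0.
\end{equation}

\begin{prop}\label{prop:generic}
Let $(Z,\cP)$ be a stability condition on $\cD_0$.
Let $\cP_\eta(\phi)$ consist of the objects which have a model $E$ with $i^*E\in\cP(\phi)$, and put $Z_\eta(E_\eta)=Z(i^*E)$.
Then $(Z_\eta,\cP_\eta)$ is a stability condition on $\cD_\eta$, with the same lattice and support constant.
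It depends continuously on $(Z,\cP)$.
\end{prop}
\begin{proof}
The class of $i^*E$ is independent of the model, since $i^*i_*$ is zero on $K_0$.
By \eqref{eq:nak} there are no morphisms from higher to lower phase.
It remains to construct HN filtrations.

By the support property, only finitely many masses occur below any given bound.
So a non-zero object of $\cD_\eta$ has a model $E$ for which $m(i^*E)$ is minimal, and we use induction on this minimum.
Let $F\to i^*E\to F'$ be the triangle in which $F\in\cP(\phi)$ is the first HN factor.
We may assume that $F'\ne0$.
Let $E^{(1)}$ be the fibre of $E\to i_*F'$.
It is another model, and its reduction $N=i^*E^{(1)}$ sits in a triangle
\[
F'\to N\to F.
\]
The map $N\to i^*E$ is the composite $N\to F\to i^*E$.

We claim that this triangle splits.
Taking cohomology with respect to the heart $\cP((\phi-1,\phi])$ gives an exact sequence
\[
0\to H^0F'\to H^0N\to F\to H^1F'\to H^1N\to0,
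\]
and $H^jF'=H^jN$ for all other $j$.
The kernel $F_0$ and image $F_1$ of $F\to H^1F'$ lie in $\cP(\phi)$.
So $m(H^1N)=m(H^1F')-m(F_1)$.
Every subobject of $H^0N$ is an extension of a subobject of $F_0$ by one of $H^0F'$.
Hence the HN polygon of $H^0N$ lies inside the convex polygon whose sides are $Z(F_0)$ followed by the sides of the HN polygon of $H^0F'$.
Comparing perimeters gives $m(H^0N)\le m(F_0)+m(H^0F')$, with equality only if the polygons coincide.
Altogether,
\[
m(N)\le m(i^*E)-2m(F_1).
\]
By minimality, $F_1=0$ and the polygons coincide.
The first HN factor of $H^0N$ then has phase $\phi$ and central charge $Z(F)$.
It meets $H^0F'$ trivially, so it maps isomorphically onto $F$.
This proves the claim.

Thus $E^{(1)}$ is again minimal, with reduction $F\oplus F'$.
Repeating the construction gives a tower $\cdots\to E^{(2)}\to E^{(1)}\to E$, whose reduction is isomorphic as a pro-object to $F$.
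By induction on $a$, its derived reduction modulo $\varpi^a$ is isomorphic to a constant pro-object for every $a$.
We work here in the natural enhancements of the derived categories.
The resulting objects form a compatible system mapping to the reductions of $E$.
Grothendieck's existence theorem for pseudo-coherent complexes \cite[Theorem 8.5.0.3]{Lur} says that $\varpi$-adic completion is an equivalence on a proper $B$-scheme.
As completion is monoidal, this also holds for $\cO_\hbar$-modules.
We obtain a triangle
\[
\widetilde F\to E\to\widetilde F'
\]
whose reduction is $F\to i^*E\to F'$.
Its terms are bounded by Nakayama's lemma.
By \eqref{eq:nak} we have $\Hom(\widetilde F,\widetilde F'[-1])=0$, so $\End(\widetilde F)$ embeds in $\Hom(\widetilde F,E)$.
A power of $\fm$ kills $E$, and hence kills $\widetilde F$.
The triangle therefore lies in $\cD_R$.

Now $\widetilde F_\eta\in\cP_\eta(\phi)$.
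Since $m(F')<m(i^*E)$, the object $\widetilde F'_\eta$ has an HN filtration by induction.
Its phases are less than $\phi$ by \eqref{eq:nak}.
This gives the HN filtration of $E_\eta$.

Finally, \eqref{eq:nak} shows that for any model $E$, the phases of $E_\eta$ lie between the extreme phases of $i^*E$.
So $\cP\mapsto\cP_\eta$ does not increase distances between slicings, which proves continuity.
\end{proof}

\end{document}
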